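# The Tannaka groups of smooth subvarieties of abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Tannaka group of a smooth nondivisible subvariety of an abelian variety in characteristic zero is big unless the subvariety is a product, a symmetric power of a curve or the Fano surface of a cubic threefold. It follows that the big monodromy theorem of Javanpeykar, Krämer, Lehn and Maculan holds without its conditions on the normal bundle, the dimension and the Euler characteristic. The main new tool is an identity between the Hessians of a one-form at its different zeros, which we deduce from the holonomy of the Kähler–Einstein metric.

## 1. Introduction

The method of Lawrence and Venkatesh [LV] turns lower bounds for monodromy groups into finiteness statements for integral points. For hypersurfaces in abelian varieties, Lawrence and Sawin [LS] obtained such bounds from the Tannaka groups of Krämer and Weissauer [KW]. Javanpeykar, Krämer, Lehn and Maculan [JKLM] did so for subvarieties of dimension $d$ in an abelian variety of dimension $g$ under three hypotheses: the normal bundle is ample, $d<(g-1)/2$, and the Euler characteristic avoids certain values. We remove all three.

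### 1.1. Big monodromy

Let $A$ be an abelian variety and $\mathcal S$ a smooth irreducible variety over an algebraically closed field of characteristic zero. Let $\mathcal X\subset A\times\mathcal S$ be smooth over $\mathcal S$ with connected fibers of dimension $d>0$ and geometric generic fiber $\mathcal X_{\bar\eta}$. A character $\chi$ of $\pi_1(A)$ gives a local system $V_\chi$ on $\mathcal S$ with fibers $H^d(\mathcal X_s,L_\chi)$.

We use the terminology of [JKLM, §1.1]. The sum $V_{\chi_1}\oplus\dots\oplus V_{\chi_n}$ has *big monodromy* if its algebraic monodromy group contains $G_1\times\dots\times G_n$ as a normal subgroup. Here $G_i$ is the special linear group of the $i$-th summand, unless $\mathcal X$ is symmetric up to translation; in that case it is the special orthogonal group for even $d$ and the symplectic group for odd $d$. *Most* means outside finitely many torsion translates of proper linear subvarieties.

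A subvariety is *nondivisible* if no nonzero translation preserves it. It is a *product*, resp. a *symmetric power of a curve*, if the sum map identifies it with $X_1\times X_2$ for subvarieties $X_i$ of positive dimension, resp. with $\operatorname{Sym}^dC$ for a smooth curve $C$ and $d\ge2$.

**Main theorem (monodromy version).** *If $\mathcal X_{\bar\eta}$ is of general type, the following are equivalent:*

1. *$\mathcal X_{\bar\eta}$ is nondivisible and is neither constant up to translation, nor a product, nor a symmetric power of a curve.*
2. *For every $n$, the sum $V_{\chi_1}\oplus\dots\oplus V_{\chi_n}$ has big monodromy for most $n$-tuples of torsion characters.*

If $\mathcal X_{\bar\eta}$ is not of general type, then $V_\chi=0$ for most $\chi$.

### 1.2. Big Tannaka groups

For a smooth connected subvariety $X\subset A$, the perverse sheaf $\delta_X$ generates a Tannaka category under convolution. Let $G$ be the derived group of the identity component of its Tannaka group. Its defining representation $V$ has dimension $N=|\chi_{\rm top}(X)|$. The Tannaka group is *big* if $G$ is $\mathrm{SL}(V)$, $\mathrm{SO}(V)$ or $\mathrm{Sp}(V)$ according to the above rule.

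**Main theorem (Tannaka version).** *Let $X\subset A$ be smooth and nondivisible of positive dimension. Then its Tannaka group is big unless $X$ is*

1. *a product,*
2. *a symmetric power of a curve, or*
3. *isomorphic to the Fano surface of lines on a smooth cubic threefold.*

*In these three cases the group is not big, except for the product of two curves of genus $2$ and the symmetric square of a curve of genus $3$.*

The closest earlier result is due to Krämer, Lehn and Maculan [KLM]. They determine when exceptional groups occur for subvarieties with ample normal bundle and $d<g/2$, which removes the values $27$ and $56$ from the numerical hypothesis of [JKLM]. The work [KM] treats unramified maps to abelian varieties, again in high codimension. In low codimension, bigness was known for hypersurfaces, apart from some cases in small dimension [LS], and for certain complete intersections [Lu]. We do not treat singular subvarieties.

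In the next four theorems, $X$ is smooth and nondivisible of positive dimension.

### 1.3. Simplicity of Tannaka groups

**Theorem A.** *The group $G$ is simple if and only if $X$ is not a product.*

For ample normal bundle and $g\ge3$ this is [JKLM, th. A]. Our proof is different. By [Kr22], the zeros of a general one-form $\xi$ on $X$ correspond to the weights of $V$. Their derivatives with respect to $\xi$ are symmetric tensors that depend linearly on the weight. Taking traces of holomorphic forms, as in Abel's theorem, we turn suitable polynomials in these tensors into endomorphisms of $\Omega^p_X$. These are scalars by a holonomy argument. The resulting identity, theorem 4.1, is used throughout the paper.

The representation $V$ is minuscule. It is self-dual exactly when $X$ is symmetric up to translation, and then it is orthogonal for even $d$ and symplectic for odd $d$ [JKLM, §1.4]. So if $G$ is simple and not big, it occurs in the following table. The last column is the Dynkin index $\frac12\sum_\mu\langle\mu,\theta^\vee\rangle^2$, where $\mu$ runs over the weights and $\theta$ is the highest root.

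| type | $V$ | $N$ | $\operatorname{ind}V$ |
|---|---|---|---|
| $A_{n-1}$, $n\ge5$ | $\operatorname{Alt}^r$, $2\le r\le n-2$ | $\binom nr$ | $\binom{n-2}{r-1}$ |
| $B_n$, $n\ge3$ | spin | $2^n$ | $N/4$ |
| $D_n$, $n\ge5$ | half-spin | $2^{n-1}$ | $N/4$ |
| $E_6$ | minuscule | $27$ | $6$ |
| $E_7$ | minuscule | $56$ | $12$ |

### 1.4. Wedge powers

**Theorem B.** *If $V$ is one of the wedge powers in the table, then $X$ is a symmetric power of a curve.*

### 1.5. Spin representations

**Theorem C.** *The spin and half-spin representations in the table do not occur.*

This includes the half-spin cases left open in [JKLM, th. C].

### 1.6. Exceptional groups

**Theorem D.** *The group $E_7$ does not occur. If $G=E_6$, then $X$ is isomorphic to the Fano surface of a smooth cubic threefold.*

Besides theorem 4.1, the proofs of theorems B–D use the Hodge cocharacter of [KLM]. They also use the observation that $G$ is a structure group for vector bundles obtained from $H^\bullet(X)$ by the BGG correspondence. Such bundles were used to bound Hodge numbers in [LP].

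### 1.7. Conventions and notation

By [JKLM, cor. 4.4, lemma A.1] we may work over $\mathbb C$. In sections 2–7, $X\subset A$ is smooth and nondivisible of dimension $d>0$ and generates $A$. Then $K_X$ is ample. Put $g=\dim A$, $T=\operatorname{Lie}A$, $S=T^\vee=H^0(A,\Omega^1_A)$ and $c_i=c_i(\Omega_X^1)$. If $X$ is a divisor, then it is ample and $N=X^g$ is divisible by $g!$.

A *quotient* is a map $\pi\colon A\to A'=A/B$ with $B$ an abelian subvariety. We then write $a=\dim A'$, $b=\dim B$ and $S'=H^0(A',\Omega^1_{A'})\subset S$.

## 2. Gauss maps, Hessians and holonomy

### 2.1. Hessians

Let $Y\subset A$ be integral with finite stabilizer. Its conormal variety $\Lambda_Y\subset A\times S$ is generically finite over $S$ [JKLM, th. 2.8]. We call the points of the fiber over $\xi$ the *zeros* of $\xi$ on $Y$.

For general $\xi$, a zero $y$ is an algebraic function of $\xi$. Its differential $dy\colon S\to T$ is the inverse of the Hessian of a local primitive of $\xi|_Y$. So $dy\in\operatorname{Sym}^2T$ has image $T_yY$. For any quotient, the restriction of $dy$ to $S'\times S'$ has rank $\dim\pi(Y)$. Indeed, the general fiber of $\pi|_Y$ is of general type, so $y$ is a nondegenerate zero on it as well.

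If $Y$ is a curve generating $A$, the zeros of $\xi$ form a hyperplane section of its Gauss map. Hence:

**(2.1)** *The tangent lines at the zeros span $\xi^\perp$. Along any pencil through $\xi$, the nonconstant zeros form one monodromy orbit.*

We multiply symmetric tensors in the commutative algebra $\bigoplus_p\wedge^pT\otimes\wedge^pT$. Then $Q^p=p!\wedge^pQ$, so $Q^p\neq0$ if and only if $p\le\operatorname{rk}Q$. Diagonalizing $Q$ shows:

**(2.2)** *If $Q,Q'\ne0$ have the same rank and $QQ'=0$, then they have the same image, of dimension at most $2$.*

**Lemma 2.1.** *If $Y\subset A$ is integral and $Y+Y$ has finite stabilizer, then $\dim(Y+Y)=2\dim Y$.*

*Proof.* Let $p\in Y+Y$ be general and $F$ a component of $Y\cap(p-Y)$. Then $T_yY\subset T_p(Y+Y)$ for general $y\in F$. So the abelian subvariety generated by $F$, which is locally independent of $p$, is tangent to $Y+Y$. It therefore stabilizes $Y+Y$, and $F$ is a point. ∎

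### 2.2. Holonomy

We use standard facts on Kähler–Einstein metrics from [Be]; see [BK] for related arguments.

**Proposition 2.2.** *If $X$ is not a product, its Kähler–Einstein metric has holonomy $\mathrm U(d)$. In particular, every endomorphism of $\wedge^pT_X$ is a scalar.*

*Proof.* Endomorphisms are parallel by Bochner's principle, so the first claim implies the second. Suppose the universal cover is irreducible. By Berger's classification, either the holonomy is $\mathrm U(d)$ or $X$ is locally symmetric of rank $\ge2$. The latter would give $b_1(X)=0$ [Ma].

Now suppose the de Rham decomposition $\prod M_i$ has several factors. On a finite étale cover the tangent bundle splits as $\bigoplus\mathcal T_i$. The components of a holomorphic one-form are holomorphic, hence closed. So $\prod M_i\to A$ is a sum of maps $M_i\to A$.

The line bundle $\bigotimes_{j\ne i}\det\mathcal T_j^\vee$ is globally generated, and its curvature is semipositive with kernel $\mathcal T_i$. The leaves of $\mathcal T_i$ are therefore components of fibers of the associated morphism, hence compact. So the image $X_i$ of $M_i$ in $A$ is a subvariety with smooth unramified normalization $\tilde X_i$, and the sum map $\prod\tilde X_i\to X$ is étale. In particular no two of the $X_i$ are translates of each other.

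Suppose $(x_i)$ and $(x_i')$ have the same sum. By uniqueness of the local de Rham decomposition, the branch of $X_i$ at $x_i$ is a translate of the branch of some $X_j$ at $x_j'$. Then $j=i$, and the translation stabilizes $X$, so it is zero. Thus the sum map is an isomorphism and $X$ is a product. ∎

## 3. From representations to geometry

### 3.1. Weights and inertia

The Hodge module $\delta_X$ generates a Tannaka category $\mathcal C$. Its group $\tilde G\subset\mathrm{GL}(V)$ satisfies $[\tilde G^\circ,\tilde G^\circ]=G$ [KLM, §1.3], and $G$ acts irreducibly [JKLM, prop. 3.3].

For $M\in\mathcal C$, the sheaf $\operatorname{gr}^FM$ on $A\times S$ is Cohen–Macaulay and its cycle is the characteristic cycle. For $M=\delta_X$ it is a line bundle on $\Lambda_X$. By Laumon's formula and Saito's strictness theorem, its Fourier–Mukai transform on $\hat A\times S$ takes convolution to tensor product. Over the open set where the transform of $\delta_X$ is a vector bundle we thus get a fiber functor, that is, a $\tilde G$-torsor; compare [Sch] and [Yu, §8].

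Let $\gamma\colon\Lambda_X\to S$ be the Gauss map and $U\subset S$ the set of forms with finitely many zeros on $X$. The torsor is defined over $\{0\}\times U$. The complement of $U$ has codimension $\ge2$, so $U$ is simply connected. Hence the monodromy group $\Gamma$ of $\gamma$ is generated by inertia elements along divisors.

The following is due to Krämer [Kr22]. We recall the construction because we need it at branch points too.

**Proposition 3.1.** *The zeros $x_\mu$ of a very general $\xi$ on $X$ can be indexed by the weights of $V$ so that:*

1. *$\Gamma$ acts through a subgroup of the Weyl group $W$, transitively on the weights.*
2. *There is a $\Gamma$-equivariant additive map $\nu\mapsto x_\nu$ from the root lattice to $A$-valued algebraic functions of $\xi$, with $x_\mu-x_{\mu'}=x_{\mu-\mu'}$.*
3. *For a summand of $\delta_X*\delta_{\pm X}$, the fiber of the characteristic cycle over $\xi$ is the sum of the points $x_\mu\pm x_{\mu'}$, where $\mu\pm\mu'$ runs over the weights of the summand with multiplicity.*

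*Proof.* For $\xi\in U$, the fiber of $\operatorname{gr}^FM$ is a sheaf of finite length on $A$, compatibly with convolution. Its decomposition by support defines a diagonalizable subgroup $D_\xi\subset\tilde G$. The linear coordinates centered at the points of the support define nilpotent elements of $\operatorname{Lie}\tilde G$ that commute with $D_\xi$.

For very general $\xi$ no two zeros differ by a torsion point, since a constant difference would stabilize $X$. So $D_\xi^\circ$ has distinct characters on $V$. Its centralizer in $\tilde G^\circ$ is then a maximal torus whose weight lines correspond to the zeros. The group $D_\xi$ centralizes this torus, so up to scalars it lies in it. This gives (2) and (3). The torsor reduces to $\tilde G^\circ$ over $U$ and $\Lambda_X$ is irreducible, which gives (1). ∎

Since $\sum x_\mu$ is constant, there is a linear map $\nu\mapsto Q_\nu$ on the complex span $\mathfrak t^\vee$ of the weights with $Q_\mu=dx_\mu$. Put $T_\mu=\operatorname{im}Q_\mu=T_{x_\mu}X$. The $Q_\mu$ are pairwise distinct by nondivisibility.

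**Lemma 3.2.** *Let $\xi_1$ be a general point of a component of the branch divisor, $w$ an inertia element there, and $\Phi_1$ the set of roots $\alpha$ with $x_\alpha(\xi_1)=0$. Then $w\in W(\Phi_1)$, and each weight of $V$ is moved by at most one irreducible component of $\Phi_1$. If $G$ is simply laced, no weight is moved by two orthogonal reflections of $\Phi_1$.*

*Proof.* The decomposition by support at $\xi_1$ extends over a small ball. It reduces the torsor to the identity component $H$ of the centralizer of $D_{\xi_1}$. This group has root system $\Phi_1$, so $w\in W(\Phi_1)$.

As $\Lambda_X$ is smooth, each local component of the zero scheme of $\xi_1$ has the form $\mathbb C[u]/(u^e)$ with $u$ a linear coordinate on $A$. Thus a nilpotent element of $\operatorname{Lie}H$ has a single Jordan block on the corresponding summand of $V$. So at most one simple factor of $H$ acts nontrivially on that summand. The summand is minuscule or trivial, so in the simply laced case it is a standard representation of type $A$. ∎

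### 3.2. Hodge numbers

Put $h^p=(-1)^{d-p}\chi(\Omega^p_X)$. By [KLM, th. C], the Hodge decomposition is given by a coweight $\lambda$ of $G$. It has the eigenvalue $p-d/2$ on $V$ with multiplicity $h^p$.

**Lemma 3.3.**

1. *We have $h^p>0$ for $0\le p\le d$.*
2. *The lines $\wedge^dT_\mu$ span a space of dimension at most $h^d$.*
3. *The support of a simple nonnegligible $M\in\mathcal C$ has dimension at most the difference between the extreme eigenvalues of $\lambda$ on the corresponding representation.*

*Proof.* (1) Suppose $h^p=0$. The set of $L\in\hat A$ with $H^\bullet(X,\Omega^p_X\otimes L)\ne0$ is then nonempty and proper. Each component is a torsion translate of some $\hat A'$ with $b\ge1$ [GL2, Si]. Let $L$ be a general torsion point of a component.

By the derivative complex theorem [GL2], every nonzero class in a complement of $\bar S'$ in $\bar S$ acts exactly on $H^\bullet(\Omega^p_X\otimes L)$. So this module is free over the exterior algebra of the complement [BGG]. In particular some $\omega\in H^{0,b}(A)$ acts nontrivially on $H^\bullet(X,L)$.

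By the decomposition theorem and generic vanishing, $\omega$ then acts nontrivially on the perverse direct images of $L|_X$ under $\pi$. Hence it does so on the general stalk of their part with some strict support $Y$. That stalk is the image of $H^\bullet_F(X_0,L)\to H^\bullet(F,L)$, where $F$ is the fiber of $\pi|_X$ and $X_0$ is the smooth preimage of a slice transversal to $Y$. For weight reasons it is spanned by Gysin images from resolutions of the components of $F$.

If $\dim F<b$, these are killed by $\omega$. Otherwise $F$ is a coset of $B$, of codimension $c\ge1$ in $X_0$ because $X$ has finite stabilizer. The stalk then consists of multiples of an Euler class of type $(c,c)$ on $F$, and these are also killed by $\omega$. This is a contradiction.

(2) Evaluation of $d$-forms at the zeros of $\xi$ factors through $H^{d,0}(X)/\xi\wedge H^{d-1,0}(X)$. This space has dimension $h^d$ because $(H^{\bullet,0}(X),\xi)$ is exact below degree $d$ [GL1].

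(3) Since $\chi(M)>0$, the lowest Hodge piece of $M$ is M-regular [PPS, §15], so it has positive Euler characteristic. Thus if the generic variation of $M$ has Hodge indices from $p_0$ to $p_1$, the index $p_1+\dim\operatorname{Supp}M$ occurs in the cohomology of a general twist of $M$. By duality so does $p_0$. ∎

### 3.3. Betti numbers

View $L\in\hat A$ as a unitary local system. Call $\eta\in H^1(A,\mathbb C)$ *resonant* for $L$ if the complex $(H^\bullet(X,L),\eta)$ has cohomology outside degree $d$. Forms in $U$ are not resonant [GL1]. The derivative complex theorem [GL2] and generic vanishing give:

**(3.1)** *If $\xi\in S$ is resonant for $L$, there is a quotient with $\xi\in S'$ such that $H^\bullet(X,L\otimes L')$ is nonzero outside degree $d$ for all $L'\in\hat A'$. In particular $X\to A'$ is not semismall.*

Let $\Sigma\subset S$ be a subspace without nonzero resonant forms. Then $\Sigma\oplus\bar\Sigma$ has none either: use conjugation and duality on $\bar\Sigma$, and degenerate $\xi+\bar\xi'$ to $\xi$ by the Hodge grading.

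For $M\in\mathcal C$ consider the linear complex with terms $H^k(A,M\otimes L)\otimes\mathcal O(k)$ on $\mathbb P(\Sigma\oplus\bar\Sigma)$. By the Künneth formula, its cohomology is a vector bundle in degree zero. The construction takes convolution to tensor product and kills the negligible summands of convolution powers. So the bundle $\mathcal E$ attached to $\delta_X$ has structure group $\tilde G$. Its Chern character is
$$\sum_k(-1)^k\dim H^{d+k}(X,L)\,t^k=\sum_j\beta_j\,(2-t-t^{-1})^j,\qquad t=\operatorname{ch}\mathcal O(1),$$
where the identity defines the integers $\beta_j$.

**Proposition 3.4.** *If $G$ is simple, then $y=\beta_1/\operatorname{ind}V$ is an integer. If $G$ is $E_6$ or $E_7$ and we can take $\dim\Sigma=3$, then $12\beta_2=y(y+1)\operatorname{ind}V$.*

*Proof.* We can always take $\dim\Sigma=2$, since $S\setminus U$ has codimension $\ge2$. As $c_1(\mathcal E)=0$, the structure group reduces to $G$.

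For $0\neq\xi\in\Sigma$, the operators $\xi,\bar\xi$ on $H^\bullet(X,L)$ satisfy the Kähler identities. Indeed they do so pointwise on forms, and the Lefschetz operators commute with harmonic projection. Hence all nonzero $u\xi+v\bar\xi$ have the same Laplacian up to a positive factor. Its kernel trivializes $\mathcal E$ on this line, so the $G$-torsor is trivial on the line.

The torsor therefore lifts topologically to the universal cover of $G$. So $c_2(\mathcal E)=\beta_1$ is a multiple of the Dynkin index.

For $E_6$ and $E_7$, every invariant quartic is a multiple of the square of the invariant quadric. Evaluating at a coroot gives $\sum\mu^4=(\sum\mu^2)^2/(2\operatorname{ind}V)$. On the Chern roots of $\mathcal E$ we have $\sum\mu^2=-2\beta_1$ and $\sum\mu^4=24\beta_2-2\beta_1$. ∎

**Lemma 3.5.** *Suppose that $G$ is simple, $d=2$, $g\ge4$, $\lambda=\theta^\vee$, and no nonzero $\xi\in S$ is resonant for the trivial local system. Then $h^2=6$ or $h^2=2$. On any $\mathbb P^3\subset\mathbb P(S)$, the line bundle attached to the highest root space is $\mathcal O(1)$ in the first case and $\mathcal O(2)$ in the second.*

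*Proof.* On $\mathbb P(S)$ the linear complexes split by antiholomorphic degree. This reduces the structure group to the centralizer of $\lambda$. The two extreme summands of $\mathcal E$ are a bundle $\mathcal F$ of rank $h^2$ and, by Serre duality, $\mathcal F^\vee$. Here
$$0\to\mathcal O(-2)\to\mathcal O(-1)^q\to\mathcal O^{p_g}\to\mathcal F\to0$$
with $q=h^{1,0}(X)$ and $p_g=h^{2,0}(X)$. The highest root space gives a line bundle $\mathcal O(k)$ and an isomorphism $\mathcal F^\vee(k)\simeq\mathcal F$.

Comparing Chern characters in degrees $j=1,3$ gives $p_gk^j-q(k+2)^j+(k+4)^j=0$. Hence $kh^2=2(q-2)$ and $q=2(k+4)/(k+1)$. As $q\ge4$, we get $k\in\{1,2\}$. ∎

### 3.4. The convolution square

Let $\sigma\colon X\times X\to A$ be the sum map. The part of $\delta_X*\delta_X$ invariant under the exchange of factors corresponds to $\operatorname{Sym}^2V$ for even $d$ and to $\operatorname{Alt}^2V$ for odd $d$. The next lemma is a variant of the idea used for $E_7$ in [KLM].

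**Lemma 3.6.** *Suppose that $d\ge2$, that $\sigma$ is generically finite onto its image, and that the invariant part is $\mathbf 1\oplus V'$ with $V'$ irreducible. Let $V''$ be a simple summand of the anti-invariant part on which the eigenvalues of $\lambda$ differ by at most $2d-2$. If a weight $\mu+\mu'$ of $V''$ has multiplicity $\ge2$ in $V'$, then $\operatorname{rk}Q_{\mu+\mu'}<2d-2$.*

*Proof.* Otherwise, by lemma 3.3(3), the support of $V''$ is the variety $Y$ swept out by $x_\mu+x_{\mu'}$. It is of general type and has dimension $2d-2$. The fiber of $\sigma$ over a general point of $Y$ has $H^2\neq0$, so it is a curve, and $\sigma$ is semismall near it.

The sum of the components of this fiber gives a summand $\delta_Y$ of the invariant part. This summand must correspond to $V'$. But $\Lambda_Y$ has multiplicity one in the characteristic cycle of $\delta_Y$, contradicting proposition 3.1(3). ∎

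## 4. Simplicity of the Tannaka group

If $X$ is a product, then $G$ is not simple [JKLM, prop. 6.5]. **In sections 4–7 we assume that $X$ is not a product.**

### 4.1. The trace identity

The map $\nu\mapsto Q_\nu$ extends multiplicatively to $\operatorname{Sym}\mathfrak t^\vee$. We write $P(Q)$ for the image of $P$.

**Theorem 4.1.** *Let $P\in\operatorname{Sym}^p\mathfrak t^\vee$ with $p>0$. If $P$ is invariant under the stabilizer $\Gamma_\mu$ of a weight $\mu$, then*
$$P(Q)=\tau\,Q_\mu^p\quad\text{for a constant }\tau\in\mathbb C.$$
*If $P$ is $\Gamma$-invariant, then $P(Q)=0$.*

*Proof.* Take a smooth projective model of the Galois closure of $\mathbb P\Lambda_X\to\mathbb P(S)$. On it each $Q_\nu$ is a holomorphic one-form with values in $T$, so $P(Q)$ is a holomorphic $p$-form with values in $\wedge^pT$. If it is $\Gamma$-invariant, it descends to $\mathbb P(S)$ and vanishes.

If it is $\Gamma_\mu$-invariant, it descends to the projective bundle $\mathbb P\Lambda_X$ and hence to $X$. As a tensor it then lies in $\wedge^pT_\mu\otimes\wedge^pT$. Being symmetric, it lies in $\wedge^pT_\mu\otimes\wedge^pT_\mu$. So the form on $X$ takes values in the subbundle $\wedge^pT_X$, and it is a global endomorphism of that bundle. By proposition 2.2 it is a scalar. The tensor $Q_\mu^p$ corresponds to $p!$ times the identity. ∎

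Applying $\Gamma$, we get the conjugate identities at all other weights with the same $\tau$. For a quotient, let $\bar Q_\nu$ be the restriction of $Q_\nu$ to $S'\times S'$.

**Corollary 4.2.** *The group $G$ is simple. Moreover, for every quotient with $a>0$:*

1. *If $\bar Q_\nu$ vanishes identically in $\xi$, then so does $Q_\nu$.*
2. *The components of the general fibers of $\pi|_X$ are not all translates of one variety of positive dimension.*

*Proof.* If $G$ is not simple, the weights are all sums $\mu=\mu_1+\mu_2$ of weights of two factors. The theorem gives $Q_{\mu_1}=\tau Q_\mu$. Varying $\mu_2$ gives $\tau=0$, and varying $\mu_1$ gives $\tau=1$.

(1) The span of the functions $Q_\mu$ is a quotient of $\mathbb C[\Gamma/\Gamma_\mu]$. By the theorem its $\Gamma_\mu$-invariants are one-dimensional, so it is irreducible. The map $Q_\nu\mapsto\bar Q_\nu$ is equivariant and nonzero, hence injective.

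(2) Otherwise $X=F+Y$ with $F\subset B$ and $Y$ generically finite over $\pi(X)$. If $f+y$ is a zero of $\xi$, so is $f'+y$ for any other zero $f'$ of $\xi$ on $F$. Such an $f'$ exists because $F$ is not unirational. Then two zeros have the same image under $\pi$, contradicting (1). ∎

This proves theorem A.

### 4.2. The tangent spaces at the zeros

**Lemma 4.3.**

1. *We have $\sum_\mu T_\mu=\xi^\perp$. In particular, if all $T_\mu$ are equal, then $X$ is a divisor.*
2. *Let $\nu$ be in the root lattice. If the stabilizer of $Q_\nu$ in $\Gamma$ fixes $\mu$, then $T_\mu\subset\operatorname{im}Q_\nu$. In particular $\operatorname{im}Q_\nu=\xi^\perp$ for general $\nu$.*

*Proof.* (1) Suppose $\Pi=\bigcap T_\mu^\perp$ has dimension $\ge2$. Then some nonzero $\xi_0\in\Pi$ has degenerate Hessian at one of the points $x_\mu$.

If the $N$ points $x_\mu$ lay on distinct connected components of the zero locus of $\xi_0$, the Stein factorization of $\gamma$ would be étale over $\xi_0$. Rational maps from smooth varieties to $A$ are regular, so $\gamma$ itself would be étale there, which it is not. Hence two of the points lie on one connected component. Their difference then lies in an abelian subvariety on which $\xi_0$ vanishes. Since $\xi$ is very general, this holds identically in $\xi$, contradicting corollary 4.2(1).

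(2) We argue as in [JKLM, prop. 6.6]. By Galois theory, $x_\mu$ is a rational function on the conormal variety of the subvariety swept out by $x_\nu$. It is constant on the conormal spaces, since these are linear. So $\ker Q_\nu\subset\ker Q_\mu$. ∎

### 4.3. Curves and divisors

For a curve and trivial $L$ we have $\beta_1=1$. By proposition 3.4, no representation in the table can occur, so the Tannaka group is big. **From now on $d\ge2$.**

For a divisor, the Lefschetz theorem gives
$$\beta_1=\sum_{k\ge1}(-1)^{k-1}k^2\binom{2d+2}{d-k}=\frac1{d+1}\binom{2d}d.\tag{4.1}$$
Moreover $6\mid N$ for a divisor. So in the spin and exceptional cases $X$ has codimension at least two.

## 5. Wedge powers

We prove theorem B. Let $V=\operatorname{Alt}^r\mathbb C^n$ with $n\ge5$ and $2\le r\le n/2$. Let $e_1,\dots,e_n$ be the weights of $\mathbb C^n$. Put $Q_i=Q_{e_i}$, and $Q_I=\sum_{i\in I}Q_i$ for $|I|=r$. The group $\Gamma\subset\mathfrak S_n$ is transitive on $r$-subsets, hence on $2$-subsets and on points [LiW].

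**Lemma 5.1.** *Each $Q_i$ has rank one.*

*Proof.* By theorem 4.1 we have $\sum_{i\in I}Q_i^2=\tau Q_I^2$ for all $I$. If $\tau=0$, then all $Q_i^2$ vanish, as desired.

Otherwise, taking second differences in $I$ gives $(Q_i-Q_j)(Q_k-Q_l)=0$ for distinct $i,j,k,l$. These differences all have the same rank. By (2.2) and since $n\ge5$, they all have the same image, of dimension $\le2$. By lemma 4.3, $X$ is then a surface in a threefold. Now (4.1) and proposition 3.4 say that $\binom{n-2}{r-1}$ divides $2$, which is false. ∎

*Proof of theorem B.* The points $z_i=x_{ne_i}$ are the zeros of $\xi$ on an integral curve $Z$ generating $A$. We claim that $r=d$, possibly after replacing $(Z,r)$ by $(-Z,n-r)$.

Suppose $X$ is a divisor. We have $d\le r$. If $r>d$, then $\binom{n-2}{r-1}\ge\binom{2d}d$, contradicting (4.1) and proposition 3.4.

Otherwise, move $\xi$ in a general pencil in $T_I^\perp$. The monodromy of the pencil fixes the zero $x_I$, so it preserves $I$. By (2.1), the moving $z_i$ all have $i\in I$ or all have $i\notin I$. After the above replacement we may assume the latter. Then $T_I=\sum_{i\in I}T_{z_i}Z$ for all $I$. By (2.1) some such sum has dimension $\min(r,g-1)$, so $r=d$.

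Up to translation, the conormal variety of $[n](X)$ is thus the $d$-th wedge power of that of $Z$, in the sense of [JKLM, §7.3]. The Gauss map of $Z$ is finite, hence so is that of $X$. Under these conditions and $d<g$, [JKLM, th. 7.6] states that $X$ is the $d$-th symmetric power of the normalization of $Z$, suitably embedded. ∎

## 6. Spin representations

### 6.1. Structure of the proof

Suppose $V$ is a spin or half-spin representation from the table. The weights of the vector representation sweep out a subvariety $Z$. We first exclude that $Z$ is a curve and treat $d=2$. For $d\ge3$, the trace identity shows that $Z$ is a surface, and we prove that it is not fibered. The smoothness of $\Lambda_X$ then forces $(d,g)=(3,5)$, which we exclude by an intersection computation.

### 6.2. The vector weights

Write the weights of $V$ as $\frac12\sum\epsilon_ie_i$ with $\epsilon_i=\pm1$. Put $Q_i=Q_{e_i}$, $Q_\epsilon=\sum\epsilon_iQ_i$ and $z_i=x_{2e_i}$.

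Apply theorem 4.1 to $\sum_{i\in O}\epsilon_ie_i$ for a $\Gamma$-orbit $O$ of indices. It shows that the $i$ with $Q_i\ne0$ form a single orbit. Since the $Q_\mu$ are distinct, at most one $Q_i$ vanishes, and only in type $D$. We discard such an index and let $n$ be the number of remaining ones. There are two cases:

- the *free case*, where every $\epsilon\in\{\pm1\}^n$ comes from a weight;
- the *parity case*, where $n\ge5$ and the weights correspond to one parity class.

We have $n\ge4$ except in type $B_3$. As $\Gamma$ is transitive on the weights, it fixes no sign vector. So the $\pm z_i$ form one orbit. They are the zeros of $\xi$ on an integral subvariety $Z=-Z$ generating $A$.

**Lemma 6.1.** *In the parity case, $\Gamma$ contains all even sign changes. In particular it is transitive on each parity class.*

*Proof.* By lemma 3.2, an inertia element involves at most three indices. So the image of $\Gamma$ in $\mathfrak S_n$ is transitive and generated by transpositions and $3$-cycles. It therefore contains $\mathfrak A_n$. Hence if the claim fails, the only sign changes in $\Gamma$ lie in $\{\pm1\}$.

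In that case $\mathfrak A_n$ acts on the weights modulo sign with an orbit whose size is a power of two and at least $2^{n-3}$. But a proper subgroup of $\mathfrak A_n$ of prime power index has index $n$ [Gu]. This is impossible for $n\ge5$. ∎

**Lemma 6.2.**

1. *The variety $Z$ is not a curve.*
2. *Let $n\ge4$, and let $P_1,\dots,P_n$ be symmetric tensors of equal rank. If $\sum\epsilon_iP_i$ has rank one for all weights, then these sums all have the same image.*

*Proof.* (1) Move $\xi$ in a general pencil in $T_\mu^\perp$. Some $z_i$ moves, by lemma 4.3. If $Z$ is a curve, the monodromy carries $z_i$ to $-z_i$ by (2.1). But it fixes $\mu$, so it preserves the set $\{\epsilon_iz_i\}$.

(2) Squaring gives $P_iP_j=0$ for $i\ne j$. By (2.2) the $P_i$ have the same image, of dimension $\le2$. In dimension two they would be $n$ orthogonal nonisotropic vectors for the determinant on $\operatorname{Sym}^2\mathbb C^2$, which is impossible. ∎

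### 6.3. Surfaces

**Proposition 6.3.** *We have $d\ne2$.*

*Proof.* Suppose $d=2$, so that $g\ge4$. The eigenvalues of $\lambda$ on $V$ are $-1,0,1$, and all occur. A half-integral $\lambda$ is then only possible in type $D_6$, where $V$ is symplectic and $d$ would be odd. So $\lambda=(1,1,0,\dots,0)=\theta^\vee$ and $h^2=N/4$.

In type $B_3$ we have $\operatorname{Sym}^2V=\mathbf 1\oplus\mathbf{35}$ and $\mathbf 7\subset\operatorname{Alt}^2V$. The weight $e_1$ has multiplicity two in $\mathbf{35}$. Two general tangent planes of $X$ meet only in $0$, since otherwise all of them would contain a common line or lie in a common $3$-space. So $\sigma$ is generically finite. Lemma 3.6 then says that $Z$ is a curve, contradicting lemma 6.2(1).

In the other types $h^2$ is a power of two and at least $4$. By lemma 3.5 some nonzero $\xi\in S$ is resonant. By (3.1) there is a quotient such that $\pi(X)$ is a curve and $H^1(X,L)\neq0$ for general $L\in\hat A'$.

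Let $X\to C$ be the Stein factorization and $F$ its general fiber. Then $\beta_1=2g(C)-2$ for such $L$, and this is a positive multiple of $N/4$ by proposition 3.4. Since $N\ge(2g(C)-2)(2g(F)-2)$, we get $g(F)\le3$.

Now replace $B$ by the abelian subvariety generated by $F$. The $\bar Q_\mu$ have rank one, so lemmas 6.2(2) and 4.3 give $a=1$. Hence $b\ge3$, and the Jacobian of $F$ is isogenous to $B$. By Torelli's theorem there are only countably many such curves in $B$ up to translation. This contradicts corollary 4.2(2). ∎

For the rest of this section let $d\ge3$, so that $g\ge5$.

### 6.4. The variety $Z$ is a surface without fibrations

**Lemma 6.4.** *The variety $Z$ is a surface, and for all $p$ and all sign vectors $\epsilon$ we have*
$$Q_\epsilon^p=p!\sum_{|I|=p}\ \prod_{i\in I}\epsilon_iQ_i.\tag{6.1}$$

*Proof.* Let $p_k$ and $s_k$ be the power sums and elementary symmetric functions of the $\epsilon_iQ_i$. By theorem 4.1, $p_k=0$ for even $k$, and $p_k=\tau_kQ_\epsilon^k$ for odd $k$ and all weights. If $\tau_3=0$, then all $Q_i^3$ vanish. Both claims then follow from lemma 6.2(1) and Newton's identities.

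Suppose $\tau_3\ne0$. Then $Q_\epsilon^3$ is a linear function of $\epsilon$, hence so is $s_3=(\frac16+\frac{\tau_3}3)Q_\epsilon^3$. But $s_3$ is a combination of the characters $\epsilon_i\epsilon_j\epsilon_k$. So $s_3=0$ and $\tau_3=-\frac12$.

Outside the parity case with $n=6$, these characters are distinct, so all $Q_iQ_jQ_k$ with distinct indices vanish. Then $0=s_4=-\frac18Q_\epsilon^4$ and $d=3$. In particular the type is not $B_3$, where $V$ is orthogonal.

In the parity case with $n=6$, the integer $d$ is odd. Suppose $d\ge5$. Both $p_5$ and $s_5=(\frac{\tau_5}5-\frac3{40})Q_\epsilon^5$ are linear in $\epsilon$, so $Q_\epsilon^5$ is too. Now $p_3s_2+p_5=(\tau_5-\frac14)Q_\epsilon^5$ is a combination of the $\epsilon_i\epsilon_j\epsilon_k$, so $\tau_5=\frac14$. The $W$-invariant $s_6=(\frac{\tau_5}5-\frac1{80})Q_\epsilon^6$ vanishes, so $d=5$.

In all cases the rank one tensor $Q_\epsilon^d\in\operatorname{Sym}^2(\wedge^dT)$ is linear in $\epsilon$. By lemma 6.2(2) all $T_\mu$ are equal. So $X$ is a divisor, a contradiction. ∎

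**Lemma 6.5.** *There is no quotient with $a\ge2$ such that $\pi(Z)$ is a curve.*

*Proof.* Suppose there is one. We may assume that the components $F$ of the general fibers generate $B$. Then $b\ge2$.

*Step 1: $\bar Q_\epsilon$ is nondegenerate for every sign vector.* We have $\bar Q_i=v_i^2$ with vectors $v_i$ spanning $\operatorname{Lie}A'$. So $\det\bar Q_\epsilon$ is a nonzero multilinear polynomial in $\epsilon$, and some $\bar Q_{\epsilon'}$ is nondegenerate. By lemma 6.1, the claim can only fail if $\bar Q_\epsilon$ is degenerate for all $\epsilon$ of the opposite parity.

Put $u_i=\sqrt{\epsilon_i'}\,v_i$. The symmetric matrix $P=(\bar Q_{\epsilon'}^{-1}(u_i,u_j))$ is a projector. Changing the signs in a set $J$ multiplies $\det\bar Q_{\epsilon'}$ by the principal minor $\det(1-2P)_J$. So all odd principal minors of $1-2P$ vanish.

The graph of its nonzero entries is then bipartite, since a shortest odd cycle would give a nonzero minor. Hence $DPD=1-P$ for a diagonal sign matrix $D$. Thus $PDP=0$, which says $\sum D_{ii}u_i^2=0$. By corollary 4.2(1), $Q_{\epsilon''}=0$ for some sign vector $\epsilon''$. Some weight differs from $\epsilon''$ in at most one sign, so $d\le2$, a contradiction.

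*Step 2: a degeneration.* For general $\xi'\in S'$ and $\xi\in S$, let $z_i^0$ be the limit of $z_i(\xi'+t\xi)$ as $t\to0$. Then $\pi(z_i^0)$ depends only on $[\xi']$. Rescale a complement of $S'$ by $\sqrt t$. The tensor $Q_i$ then converges to
$$Q_i^0=Q_i'\oplus Q_i'',\qquad 2Q_i'=\partial_{\xi'}\pi(z_i^0),\quad 2Q_i''=\partial_\xi z_i^0,$$
on $S'\oplus S/S'$. The first block kills $\xi'$ and the second kills $\xi$. We claim that
$$\prod_{i\in I}Q_i^0=0\quad\text{whenever }|I|=g-2.\tag{6.2}$$

Otherwise, by (6.1), some $Q^0_\epsilon$ has rank $g-2$. We can take $\epsilon$ to be a weight, except possibly in the parity case with $n=2(g-2)$. In that case (6.1) shows that $Q_\epsilon^{g-1}=0$ for all sign vectors, because this holds for the weights.

So the variety swept out by $\sum\epsilon_iz_i$ has dimension $\le g-2$, and the points $\sum\epsilon_iz_i^0$ are dense in it. Its image in $A'$ then has dimension $<a$. This contradicts step 1 and proves (6.2).

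*Step 3: the fibers.* Let $k$ be the number of zeros of $\xi$ on $F$. By (2.1), choose zeros $y_1,\dots,y_{a-1}$ of $\xi'$ on $\pi(Z)$ with independent tangent lines. Let $F_j$ be a fiber component over $y_j$. Every zero of $\xi$ on $F_j$ is a limit $\pm z_i^0$, and we absorb the sign into the labeling. For such $i$, the rank one tensors $Q_i'$ and $Q_i''$ are those of the curves $\pi(Z)$ and $F_j$.

Suppose $k\ge2b-1$. Let $I$ consist of a set $I_1$ of $b$ zeros on $F_1$ and one zero on each other $F_j$. Then (6.2) gives
$$\sum_{J\subset I_1,\ |J|=b-1}\ \prod_{i\in J}Q_i''=0.$$
For $k\ge2b-1$, the inclusion matrix of $(b-1)$-subsets in $b$-subsets is injective. So every summand vanishes, contradicting (2.1) for $F_1$.

Thus $k\le2b-2$. By Clifford's theorem, the normalization of $F$ has genus $b$ or is hyperelliptic. In either case the general fibers are translates of each other. In the first case this follows from Torelli's theorem. In the second, translate the fibers to be symmetric. If they moved, they would sweep out a surface whose quotient by $\pm1$ is uniruled but carries a nonzero two-form; compare [Pi].

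As in corollary 4.2(2), two zeros on $Z$ now have the same image under $\pi$. This contradicts corollary 4.2(1). ∎

In particular, a general point $z\in Z$ is an isolated zero of every nonzero $\xi\in(T_zZ)^\perp$.

**Lemma 6.6.** *For general $(x,z)\in X\times Z$ we have $T_xX\oplus T_zZ=T$.*

*Proof.* As $g\ge d+2$, it suffices to show that the two spaces span $T$. Suppose not, and fix $x$. The variety of pairs $(z,\xi)$ with $\xi\perp T_xX+T_zZ$ has a unique component dominating $Z$. This component is stable under $z\mapsto-z$ and has dimension $\ge g-d$.

Since $z$ is an isolated zero, the component dominates $(T_xX)^\perp$. So the monodromy over $(T_xX)^\perp$ carries some $z_i$ to $-z_i$. This is impossible, as in lemma 6.2(1). ∎

### 6.5. The Hessians of $Z$

**Lemma 6.7.** *For general $z\in Z$, no nonzero $\xi_0\in(T_zZ)^\perp$ has vanishing Hessian at $z$. Consequently $(d,g)=(3,5)$.*

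*Proof.* The second claim follows from the first, which gives $g-2\le3$.

Suppose there is such a form. Let $R$ and $\mathcal O$ be the analytic local rings of $S$ at $\xi_0$ and of $\Lambda_Z$ at $(z,\xi_0)$. Then $\mathcal O$ is free over $R$ of rank $k\ge4$. Its fiber is $\bar{\mathcal O}=\mathbb C\{s,t\}/(f_1,f_2)$ with $f_1,f_2\in(s,t)^2$. After relabeling and changing signs, the zeros converging to $z$ are $z_i=z+2u_i$ for $i\le k$, with $u_i\in T$ small.

We first show that $x_{e_i-e_j}=u_i-u_j$ for $i,j\le k$. A priori the two sides differ by a constant $2$-torsion point. Let $w$ be an inertia element at a general branch point near $\xi_0$. If $e_j=we_i$, then both sides vanish at that point, because $we_i-e_i\in\mathbb Z\Phi_1$ by lemma 3.2. These inertia elements generate the local monodromy, which is transitive on $z_1,\dots,z_k$. This proves the claim. It follows that $x_{e_i+e_j}=z+u_i+u_j$.

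Suppose some weight has $\epsilon_1=\dots=\epsilon_k=-1$. Let $(x_0,\xi_0)\in\Lambda_X$ be a limit of the corresponding zero, with local ring $\mathcal O_0$. By connectedness, all general zeros $x$ near this point have the same signs $\epsilon_1,\dots,\epsilon_k$. The points $x+z+u_i+u_j$ with $i<j\le k$ are therefore distinct zeros on $X$. Let the coordinates of $A$ act on
$$\mathcal M=\operatorname{Alt}^2_R\mathcal O\otimes_R\mathcal O_0$$
through this sum. Then $\mathcal M$ is finite over the local ring of $A\times S$ at $(x_0+z,\xi_0)$. It is Cohen–Macaulay of dimension $g$ because it is free over $\mathcal O_0$. Generically it is a line bundle on $\Lambda_X$.

As $\Lambda_X$ is smooth, the Auslander–Buchsbaum formula shows that $\mathcal M$ is free of rank one on $\Lambda_X$. So its quotient $\operatorname{Alt}^2\bar{\mathcal O}$ is a cyclic module. But every ideal $J\subset\bar{\mathcal O}$ of colength two gives a surjection onto the residue field $\det(\bar{\mathcal O}/J)$, and distinct ideals give independent surjections. There are infinitely many such ideals, a contradiction.

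If there is no such weight, then $k=n\ge5$ and the weights have an odd number of plus signs. The zeros with three plus signs are $x_0(\xi)+u_i+u_j+u_l$, with $x_0$ holomorphic near $\xi_0$. The same argument shows that $\operatorname{Alt}^3\bar{\mathcal O}$ is cyclic. As $k\ge5$, the quadratic parts of $f_1,f_2$ have a common factor, say $t$. So $(s,t)^2$ and $(t,s^3)$ are two ideals of colength three, again a contradiction. ∎

### 6.6. Threefolds in fivefolds

*Proof of theorem C.* Let $z\in Z$ be general and $\Pi=\mathbb P((T_zZ)^\perp)\simeq\mathbb P^2$. By lemma 6.7, the forms with degenerate Hessian at $z$ make up a smooth conic $C\subset\Pi$. We now write $\gamma$ for the projectivized Gauss map.

*(i) The conic lies in $\mathbb P(U)$.* Take a resolution of $Z$ to which the tangent planes extend. A form outside $U$ is conormal along a curve $D$ on this resolution. The forms conormal along $D$ make up a linear space $S_D$ of dimension $\le3$. By lemma 6.5, only countably many $D$ have $S_D\ne0$.

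Suppose $C$ meets $\mathbb P(S_D)$ for general $z$. Since $z$ is an isolated zero, $\dim S_D=3$, and a general member of $S_D$ has a degenerate zero at a general point of $Z$. But $S_D$ generates the cotangent space there, by lemma 6.5 and the Castelnuovo–de Franchis theorem. This contradicts Sard's theorem.

*(ii) The $Q_i$ are linearly independent functions.* The ramification divisor of $\Lambda_Z\to S$ is reduced along $\{z\}\times C$. So at a general point of $C$ exactly two zeros, say $z_1$ and $z_2$, meet at $z$. Lemma 3.2 gives $\Phi_1=\{\pm(e_1-e_2)\}$, and the inertia element is the corresponding reflection.

The kernels of the Hessians along $C$ run through all tangent directions at $z$. Hence the pair $(z_1,z_2)$ dominates $Z\times Z$. Only one component of $\Lambda_Z\times_S\Lambda_Z$ does so. Thus $(z_1,z_2)$ and $(z_1,-z_2)$ are conjugate, and $\Gamma$ contains the reflections in both $e_1\pm e_2$.

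The kernel of $\nu\mapsto Q_\nu$ is $\Gamma$-stable and contains no root. So it is orthogonal to $e_1$, and by transitivity to $e_1,\dots,e_n$.

*(iii) The map $\gamma^{-1}(\Pi)\to X$ is injective away from finitely many points of $X$.* Its fiber over $x$ is at most a point unless $T_zZ\subset T_xX$. Suppose this happens along a curve of points $x$. By (i), the lines $\mathbb P((T_xX)^\perp)$ then sweep out $\Pi$. So for general $\xi$ the set $J=\{i:\operatorname{im}Q_i\subset T_\mu\}$ is nonempty. Theorem 4.1 applied to $\sum_{i\in J}\epsilon_ie_i$, together with (ii), shows that $J$ contains all indices. This contradicts lemma 4.3.

*(iv) The intersection $X\cap(X+z)$ has dimension at most one.* Otherwise we get a four-dimensional family of pairs $(x,z)$ with $x,x-z\in X$. Up to exchanging $x$ and $x-z$, it dominates $X$. At a general member, $T_xX$ and $T_{x-z}X$ have a common conormal form $\xi$, which also kills $T_zZ$.

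For fixed $x$ the point $z$ moves in a curve. Since $z$ is an isolated zero, $\xi$ moves too, so $\xi$ is general. We get $Q_\mu-Q_{\mu'}=\pm2Q_i$, contradicting (ii).

*(v) The count.* Over $\Pi$ one of the zeros on $Z$ is the fixed point $z$. Sort the components of $\gamma^{-1}(\Pi)$ that dominate $\Pi$ by the sign attached to $z$, and let $D_z$ and $D_{-z}$ be their images in $X$. By (iii) these divisors have no common component. They are algebraically equivalent because $Z$ is irreducible. Both lie in the canonical divisor $\{x:T_xX+T_zZ\ne T\}$ given by lemma 6.6. The Hodge index theorem gives
$$c_1\cdot D_z\cdot D_{-z}\le\tfrac14c_1^3.$$

The preimage of a line under $\gamma$ has class $c_2$ in $X$. By (i)–(iii), the preimage of $C$ therefore gives
$$2c_2=[R_+]+[R_-]+2[R_0].$$
Here $R_\pm$ and $R_0$ are the reduced curves on which $\epsilon_1=\epsilon_2=\pm1$, resp. $\epsilon_1\ne\epsilon_2$.

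We have $R_0\subset D_z\cap D_{-z}$ and $R_+=R_-+z$. Along $R_\pm$, the varieties $X$ and $X\pm z$ have a common conormal form, so they meet with multiplicity $\ge2$. By (iv) and the self-intersection formula, $2c_1\cdot R_\pm\le c_1(c_1^2-c_2)$. Altogether
$$2c_1c_2\le c_1^3-c_1c_2+\tfrac12c_1^3,$$
that is, $c_1^3\ge2c_1c_2$.

But the normal bundle has rank two, so its third Chern class $c_1^3-2c_1c_2+c_3$ vanishes. As $c_3=N>0$, this is a contradiction. ∎

## 7. Exceptional groups

Let $G$ be $E_6$ or $E_7$, with Bourbaki's numbering of the simple roots. In both cases the squares of the weights span $\operatorname{Sym}^2\mathfrak t^\vee$.

**Lemma 7.1.** *Let $K\subset T$ be a subspace. If every $T_\mu$ has image of dimension $\le1$ in $T/K$, then so does $\xi^\perp$. In particular, if $\pi(X)$ is a curve, then $a=1$.*

*Proof.* The $2\times2$ minors of $Q_\nu\colon S\to T/K$ are quadrics in $\nu$ that vanish at all weights. So they vanish identically. Now apply lemma 4.3(2). ∎

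### 7.1. The group $E_7$

Suppose $G=E_7$. Then $d$ is odd, and we may assume $X=-X$.

**Lemma 7.2.** *We have $d=3$, $\lambda=\varpi_2^\vee$ and $(h^p)=(7,21,21,7)$.*

*Proof.* The involution $-1$ has isolated fixed points on $X$. The holomorphic Lefschetz formula therefore gives $\sum h^pt^p\equiv h^0(1+t)^d$ modulo $2$.

On the other hand, restrict $V$ to $A_1^7\subset E_7$. It is the sum of seven tensor products $\mathbf2\otimes\mathbf2\otimes\mathbf2$, indexed by the lines $\ell$ of the Fano plane. Let $m_i\in\mathbb Z$ be the values of the seven roots on $\lambda$. Then $\sum h^pt^p$ is a sum of monomial multiples of the products $\prod_{i\in\ell}(1+t^{m_i})$.

Each sum $\sum_{i\in\ell}m_i$ is odd. So the indices with odd $m_i$ form a line or the whole plane. In both cases an odd number of lines have all $m_i$ odd. Thus $\sum h^pt^p$ vanishes modulo $2$ to order exactly three at $t=1$, and $d=3$.

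This leaves $\lambda=\varpi_2^\vee$ or $\varpi_7^\vee$. The latter has $h^3=1$, so $X$ would be a divisor by lemmas 3.3(2) and 4.3. ∎

**Lemma 7.3.** *We have $g=5$.*

*Proof.* Suppose $g\ge6$. Let $B$ be the identity component of the stabilizer of $X+X$. By lemma 2.1, $\dim(X+X)=b+2\dim\pi(X)$. If $\pi(X)$ is a surface, then $b\ge2$. If $\dim\pi(X)\le1$, then $X+X=A$ by lemma 7.1. So in all cases $\sigma$ is generically finite onto its image.

We have $\operatorname{Alt}^2V=\mathbf1\oplus\mathbf{1539}$, in which the roots have multiplicity six. The adjoint representation lies in $\operatorname{Sym}^2V$, and its eigenvalues for $\lambda$ lie in $[-2,2]$. By lemma 3.6, $\operatorname{rk}Q_\alpha\le3$ for all roots $\alpha$.

For any weights $\mu\ne\pm\mu'$, one of $\mu\pm\mu'$ is a root. Hence $\dim(T_\mu+T_{\mu'})\le4$. So the $T_\mu$ contain a common plane or lie in a common $4$-space. By lemmas 7.1 and 4.3, we get $g\le5$. ∎

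**Lemma 7.4.** *For every quotient with $b\le2$, the map $X\to A'$ is semismall.*

*Proof.* Otherwise $b=2$, and either $\pi(X)$ is a surface, or $\pi|_X$ is generically finite and $X$ contains a coset of $B$.

*First case.* By (3.1), the groups $H^{3-p}(X,\Omega^p_X\otimes L)$ form vector bundles $\mathcal V^p$ on $\hat A$ outside codimension two. Their structure group is the centralizer of $\lambda$, whose center is one-dimensional modulo scalars. So $c_1(\mathcal V^p)/h^p$ is proportional to $p-\frac32$, and $c_1(\mathcal V^0)=c_1(\mathcal V^1)$. By Grothendieck–Riemann–Roch this says that $-\frac1{12}(c_1^2+c_2)$ and $\frac14(c_1^2-3c_2)$ have the same image in $H_2(A,\mathbb Q)$. That is, $c_1^2-2c_2$ maps to zero.

Let $Y\subset X$ be the preimage of a general hyperplane section of $\pi(X)$, and let $C$ be the normalization of that section. By the above, the smooth surface $Y$ satisfies $c_1(Y)^2=2c_2(Y)$. It is a divisor in the $B$-bundle $A\times_{A'}C$, so adjunction gives $Y^3=0$.

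Hence three general $B$-translates of $Y$ do not meet. Equivalently, the map
$$Y\times_CY\times_CY\to B^2,\qquad(y,y',y'')\mapsto(y-y',y-y'')$$
is not dominant. The image of $F^3$ for a single general fiber $F$ already has dimension three. So this image is independent of $F$. It determines $F$ up to translation, which contradicts corollary 4.2(2).

*Second case.* Let $\ell>0$ be the number of cosets in $X$. For general $L\in\hat A'$, the decomposition theorem gives $\beta_1=\dim H^2(X,L)=\ell$. So $\ell\ge12$ by proposition 3.4.

The conormal bundle $\mathcal L$ of a coset in $X$ is the restriction of $K_X$. It is ample and generated by $S'$, so $\mathcal L^2\ge6$. A general $\xi'\in S'$ vanishes along a smooth curve in $|\mathcal L|$, with nondegenerate normal Hessian. A general perturbation of $\xi'$ has $\mathcal L^2$ zeros near this curve. Thus $56=N\ge72$, which is absurd. ∎

*Proof that $E_7$ does not occur.* By lemmas 7.1 and 7.4, $X$ is nondegenerate: $\dim\pi(X)=\min(d,a)$ for all quotients. A normal nondegenerate subvariety of dimension $>g/2$ has the same algebraic fundamental group as $A$ [De]. So $b_1(X)=10$.

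For trivial $L$ we get $\beta_2=b_1(X)-6=4$. By (3.1) and lemma 7.4 we can take $\dim\Sigma=3$ in proposition 3.4. Then $y(y+1)=4$, which is impossible. ∎

### 7.2. The group $E_6$: reduction to surfaces

Suppose $G=E_6$. Since $N$ is odd, $d$ is even. Call two weights *adjacent* if they belong to a triple of weights with sum zero. This is the incidence graph of the $27$ lines on a cubic surface. It is connected with eigenvalues $10,1,-5$, and the eigenspace for $-5$ consists of the linear functions.

**Lemma 7.5.** *We have $d=2$.*

*Proof.* By theorem 4.1, for $k\le d$ we have $\sum_{\mu'}Q_{\mu'}^k=\tau_kQ_\mu^k$, where $\mu'$ runs over the ten weights adjacent to $\mu$. So $\mu\mapsto Q_\mu^k$ is an eigenfunction. Thus $\tau_0=10$ and $\tau_k\in\{1,-5\}$ for $k>0$.

The vectors $\mu+2\mu'$ come in opposite pairs, so $\sum_j\binom kj2^j\tau_j=0$ for odd $k\le d$. For $k=1,3,5$ this forces $(\tau_1,\dots,\tau_5)=(-5,1,1,1,-5)$. For $k=7$ it reads $448\tau_6+128\tau_7=2496$, which has no solution. So $d\le6$.

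Suppose $d=6$. Then $Q_\mu^5$ is linear in $\mu$. So for adjacent weights, $Q_\mu^5+Q_{\mu'}^5$ has rank six on $\wedge^5S$. If $T_\mu\ne T_{\mu'}$, its rank would be at least ten. So all $T_\mu$ are equal and $X$ is a divisor, a contradiction.

Suppose $d=4$. Then $\lambda$ is $2\varpi_2^\vee$, $\varpi_1^\vee+\varpi_6^\vee$ or $\varpi_4^\vee$. The Hodge numbers are $(6,0,15,0,6)$, $(1,8,9,8,1)$ or $(3,6,9,6,3)$, respectively. Lemmas 3.3 and 4.3 exclude the first two. In the third case the $T_\mu$ lie on a plane section of the Grassmannian in its Plücker embedding.

Any two orthogonal reflections move a common weight. So by lemma 3.2, $\Gamma$ is generated by reflections, which move twelve weights, and by elements of order three with fixed weights. Neither kind can permute three blocks of nine weights nontrivially. Hence there are at least nine distinct $T_\mu$.

The plane section is cut out by conics, so it contains a curve. A $3$-Sylow subgroup of $\Gamma$ is transitive and preserves each component of the section. So all $T_\mu$ lie on a line or a plane in the Grassmannian, or the section is a smooth conic.

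In the case of a smooth conic, $\dim\xi^\perp=6$, and the $T_\mu$ contain a common plane $K$. Distinct $T_\mu/K$ are complementary in $\xi^\perp/K$. A general $Q_\nu$ has rank six, so it does not vanish modulo $K$. By transitivity no $Q_\mu$ does. If a triple with sum zero had $T_\mu\ne T_{\mu'}$, the third space $T_{\mu''}/K$ would meet both $T_\mu/K$ and $T_{\mu'}/K$, which is impossible. So all $T_\mu$ would be equal, a contradiction.

Thus the $T_\mu$ contain a common $3$-space or lie in a common $5$-space. By lemmas 7.1 and 4.3, the normal bundle has rank two. Let $n_1,n_2$ be its Chern classes, so that $\sum c_i=(1-n_1+n_2)^{-1}$. By Riemann–Roch, the Hodge numbers give
$$c_4=27,\qquad c_1c_3=162,\qquad -c_1^4+4c_1^2c_2+3c_2^2+c_1c_3-c_4=2160.$$
Substituting yields $5\,n_1^2n_2=1458$, which is absurd. ∎

### 7.3. The group $E_6$: surfaces

By lemma 7.1, the surface $X$ is nondegenerate. For $g\ge5$, [KLM, th. B] states that a smooth nondivisible nondegenerate surface with group $E_6$ is a Fano surface. So the following completes the proof of theorem D.

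**Proposition 7.6.** *If $g=4$, then $X$ also embeds with group $E_6$ in an abelian fivefold that it generates.*

*Proof.* Lifting $X$ along an isogeny does not change $G$ [JKLM, cor. 3.5]. So we may assume that $\pi_1(X)\to\pi_1(A)$ is onto.

*Step 1: the convolution squares.* By (3.1) and lemma 7.1, the resonant forms for any $L$ lie on countably many lines. So proposition 3.4 applies with $\dim\Sigma=3$. For nontrivial $L$ it gives $y(y+1)=0$, hence $H^1(X,L)=0$. By (3.1), no nonzero form is then resonant for the trivial local system.

It also follows that the only negligible summand of $\delta_X*\delta_{\pm X}$ is one copy of $\mathbb C_A[4]$. Indeed, any other negligible summand would have cohomology outside degree zero after some nontrivial twist [KW]. The remaining summands are
$$V\otimes V^\vee=\mathbf1\oplus\mathbf{78}\oplus\mathbf{650},\qquad\operatorname{Sym}^2V=V^\vee\oplus\mathbf{351}',\qquad\operatorname{Alt}^2V=\mathbf{351}.$$

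*Step 2: an elliptic curve.* Let $\Delta\colon X\times X\to A$ be the difference map, and let $P$ be the summand of $\delta_X*\delta_{-X}$ for $\mathbf{78}$. Write $H^{p,0}_P\subset H^{p,0}(X\times X)$ for its part of the holomorphic forms. We have $H_P^{0,0}=0$, $\lambda=\theta^\vee$ and $h^2=6$.

By lemma 3.5, the complex with terms $H_P^{p,0}\otimes\mathcal O(p-4)$ resolves $\mathcal O(1)$ on $\mathbb P^3$. Twisting by $\mathcal O(-1)$ and taking cohomology shows that $H_P^{1,0}$ is spanned by a single form $\psi\neq0$. In particular $P$ has support $A$.

The summand $P$ is defined over $\mathbb Q$, and its cohomology is stable under the exchange of factors. So there are an elliptic curve $E$ and a nonconstant map $\varphi\colon X\to E$ such that $\psi$ is the differential of $\varphi(x)\pm\varphi(y)$. Consider
$$f\colon X\times X\to A\times E,\qquad(x,y)\mapsto(x-y,\ \varphi(x)\pm\varphi(y)).$$

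*Step 3: $f$ is not birational onto its image.* A $3$-Sylow subgroup of $\Gamma$ has order $\ge27$ and acts faithfully on the lattice generated by the $Q_\mu$. By Minkowski's bound this lattice has rank six. So $\nu\mapsto Q_\nu$ is injective on the weight lattice.

Choose adjacent weights with $T_\mu\ne T_{\mu'}$. By lemma 4.3(2), the binary cubic $\det(uQ_\mu+vQ_{\mu'})$ on $S/\xi$ is nonzero. It vanishes at $(1,0)$, $(0,1)$ and $(1,1)$, hence not at $(1,-1)$. So $x_\mu-x_{\mu'}$ sweeps out a divisor, over which $\Delta$ ramifies.

As $\mu-\mu'$ is not a root, proposition 3.1(3) shows that $P$ is unramified along this divisor. The form $\psi$ has coefficients in the local system of $P$. So $\psi$, and with it $f$, is invariant under the nontrivial local inertia.

*Step 4: the sign is minus.* The four-dimensional components of $\{x+y'=x'+y\}\subset X^4$ form a basis of $\operatorname{End}(\delta_X*\delta_X)$. By step 1 there are four of them. The exchange $x'\leftrightarrow y$ acts with trace $2$, so it fixes two components. It interchanges $\{x=x',y=y'\}$ and $\{x=y,x'=y'\}$, so it preserves each of the other two.

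Suppose the sign is plus, and let $(x,y)\ne(x',y')$ lie in a general fiber of $f$. Then $\varphi(x)+\varphi(y)=\varphi(x')+\varphi(y')$, and the same holds with $x'$ and $y$ exchanged. Hence
$$2\varphi(x)=2\varphi(y'),\qquad2\varphi(y)=2\varphi(x').$$
If $\deg f\ge3$, applying this to three points of the fiber gives $2\varphi(x)=2\varphi(y)$, which is absurd.

If $\deg f=2$, we get an involution of $X\times X$ over $A$. It is regular because the canonical class is ample. By proposition 2.2 it preserves or exchanges the factors. So $X$ is divisible or symmetric up to translation, and both are false.

*Step 5: conclusion.* Since $\psi$ does not lie in the constant summand, $d\varphi\notin S$. So the graph of $\varphi$ generates $A\times E$. It is nondegenerate, because a map onto a curve of genus $\ge2$ would produce a nonzero resonant form in $S$.

Its difference map is $f$, whose image has finite stabilizer [JKLM, lemma 2.7, th. 2.8]. As $\deg f\ge2$, the new representation $V\otimes V^\vee$ has at least two nontrivial constituents. The graph is not symmetric, so its group is not big. Since $N=27$, the table leaves only $E_6$. ∎

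## 8. Proof of the main theorems

### 8.1. The Tannaka version

The first assertion follows from theorems A–D and the table.

For a product, $G$ is not simple, so it can only be big if it is $\mathrm{SO}_4$. This happens exactly when both factors have $N=2$. By lemma 3.3(1) they are then curves of genus two.

For the $d$-th symmetric power of a curve of genus $h$, we have $V=\operatorname{Alt}^d\mathbb C^{2h-2}$ with $2\le d\le h-1$ [JKLM, lemma 7.2]. The group is big only for $h=3$.

For a Fano surface, the group in the Albanese variety is $E_6$ [Kr16]. So the third convolution power has a skyscraper summand. This persists after pushing forward to $A$, and the group is not big. ∎

### 8.2. The monodromy version

The necessity of (1) is explained in [JKLM, §1.1]. The two exceptional surfaces with big Tannaka group cause no problem, since they are constant up to translation by Torelli's theorem.

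Assume (1). Suppose first that $\mathcal X_{\bar\eta}$ is a Fano surface. As $6\nmid27$, it generates an abelian subvariety of dimension at least four. So the intermediate Jacobian $J$ of the cubic has a constant factor of dimension $\ge4$ up to isogeny. The derivative of the period map therefore takes values in tensors of rank $\le1$ in $\operatorname{Sym}^2\operatorname{Lie}J$.

By Griffiths' description in terms of the Jacobian ring, this derivative is injective on deformations of the cubic. Its values annihilate the partial derivatives of the cubic, and these have no common zero. So no value has rank one, and the family is isotrivial. It is then constant up to translation by [JKLM, cor. 4.8], contrary to (1).

Hence $G$ is big by the Tannaka version and simple by theorem A. Now apply [JKLM, th. 4.10], which is due to Lawrence and Sawin and has no positivity or dimension hypothesis. For a nondivisible family that is not constant up to translation and has simple $G$, it states that the algebraic monodromy group contains $G^n$ as a normal subgroup for most $n$-tuples of characters. This is (2). ∎
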